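\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{A finitely presented infinite semigroup with the identity $x^2=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short solution of the problem of L.~N.~Shevrin and M.~V.~Sapir on finitely presented nilsemigroups. The first solution, by I.~A.~Ivanov-Pogodaev and A.~Ya.~Kanel-Belov, gives the identity $x^9=0$. Our semigroup satisfies $x^2=0$.

Each letter consists of a control and a datum, and the data of a word spell a word of half the length over the same alphabet. Three families of relations, of lengths $2$, $2$ and $5$, reproduce themselves on this shorter word. A fixed point of the halving gives infinitely many elements, and induction on the period reduces every square to zero. The proof uses no outside results.
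\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is a short and complete proof of the following statement.

\medskip
{\bf Theorem.} {\it There is an infinite finitely presented semigroup with zero in which the identity $x^2=0$ holds.}
\medskip

Since $x^2=0$ implies $x^9=0$, this contains the theorem of I.~A.~Ivanov-Pogodaev and A.~Ya.~Kanel-Belov \cite{IK1,IK2,I3}. The exponent $2$ is the least possible. We first recall where the question comes from.

\subsection{The Burnside problem for semigroups}

A.~Thue \cite{Thue} found an infinite square-free word in three letters. Declaring zero all words that do not occur in it, one obtains an infinite finitely generated semigroup with the identity $x^2=0$; see M.~Morse and G.~A.~Hedlund \cite{MH}. This takes infinitely many relations. Finitely many relations of the form $u=0$ can never suffice, because a finite list of words avoided by an infinite word is also avoided by a periodic one.

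\subsection{The finitely presented case}

The next question appears in the Sverdlovsk Notebook; its history is described in \cite{IK1}.

\medskip
{\bf Question (L.~N.~Shevrin, M.~V.~Sapir).} {\it Can a finitely presented nilsemigroup be infinite?}
\medskip

The affirmative answer in \cite{IK1,IK2,I3} occupies about two hundred pages. Words there encode paths on a family of uniformly elliptic complexes, and the relations come from a deterministic coloring of these complexes. I.~A.~Ivanov-Pogodaev and S.~Malev \cite{IM} gave a short solution of a weaker problem, in which a square has to vanish only when it stands to the right of a distinguished letter.

A recent preprint of OpenAI \cite{OA} constructs an infinite-dimensional finitely presented nil algebra and an infinite finitely presented periodic group. The relations of that algebra have the forms $u=v$ and $u=0$ for words $u,v$. Its monomials therefore give a second answer to the question, although the nil property is stated there without a common exponent.

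\section{Finite presentations and self-simulation}

\subsection{Systems that simulate themselves}

Local rules can enforce an infinite hierarchy by simulating themselves on a larger scale. This idea goes back to P.~G\'acs \cite{Gacs} for cellular automata and to B.~Durand, A.~Romashchenko and A.~Shen \cite{DRS} for tilings.

The work closest to ours is \cite[Section~2]{OA}, which applies the idea to word relations. We share its general plan: an encoding respects zero and nonzero words, and every long nonzero word equals an encoded one apart from bounded ends. The shape of our blocks, a head with marked cells to its left and right, also occurs there. Running a process, using its result and running it backwards is a device of C.~H.~Bennett \cite{Ben}.

In \cite{OA} an encoded relation is verified by a computation. This requires a program fixed point, certificates, a reversible verifier and a sequence of growing alphabets. The new point here is that an encoded relation need not be verified at all. One family of relations performs it outright, and this family simulates itself by means of a single permutation of nine symbols.

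\subsection{Outline of the proof}

A letter is a pair (control, datum) of symbols from one finite set $Q$. Thus four consecutive data spell a two-letter word. The {\it short} relations have length two. They forbid ill-formed pairs and let a head move and exchange neighboring data. A {\it long} relation applies a short relation to the word spelled by the four data preceding an {\it active} control.

Now regard all the data as the spelling of a word of half the length. A short relation on that word is performed by a long relation. To perform a long relation on it, the head gathers the four relevant data, and becomes active if the relevant encoded control is active. Then a long relation does the job again, so no further relations are needed.

The controls also carry addresses modulo $40$. A periodic word is either zero because its addresses do not match, or it encodes a word with half the period, and we proceed by induction.

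\subsection{Presentations with zero}\label{conv}

Our relations are of two kinds: {\it replacements} $u=v$, where $u,v$ are words of equal length, and {\it zero relations} $u=0$. Replacements can be applied in both directions. A word equals zero exactly when replacements turn it into a word containing the left side of a zero relation. Two nonzero words are equal exactly when replacements connect them, and then they have the same length. To get an ordinary finite semigroup presentation, add a generator $0$ and the relations $0a=a0=0$ for all generators $a$.

\subsection{Contents of the sections}

Section~\ref{constr} defines the semigroup. Section~\ref{sim} shows that it simulates itself. Section~\ref{fin} deduces the theorem.

\section{Structure of the semigroup}\label{constr}

\subsection{Letters and configurations}

Consider a row of nine places, each holding a symbol. A head travels along the row by unit steps, following the route
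$$
1\to 9\to 6\Rightarrow 7\to 4\Rightarrow 6\to 2\Rightarrow 5\to 9 .
$$
There are $28$ steps. Let $j_s$ be the place of the head after $s$ steps; thus $j_s=s+1$ for $s\le 8$, and $j_{28}=9$. The steps belonging to double arrows are {\it exchanging}: the symbols in the old and new places of the head are interchanged. The other steps move no symbols. So the head carries the sixth symbol to place $7$, the fourth to place $6$ and the second to place $5$. The total effect is
\begin{equation}\label{perm}
c_1x_1c_2x_2c_3x_3c_4x_4c_5\ \longmapsto\ c_1c_2c_3c_4\,x_1x_2x_3x_4\,c_5 .
\end{equation}

\begin{definition}
The {\it states} are the symbols $h_0,\dots,h_{28}$, $l_1,\dots,l_8$, $r_2,\dots,r_9$. The {\it blocks} are the following words in the states, where $j=j_s$:
$$
B_s=\begin{cases}
l_1\cdots l_{j-1}\,h_s, & 0\le s\le 8,\\
l_1\cdots l_{j-1}\,h_s\,r_{j+1}\cdots r_9, & 8<s\le 28.
\end{cases}
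$$
\end{definition}

The block $B_s$ shows the head after $s$ steps, together with the places visited so far. In particular $B_0=h_0$, and all other blocks begin with $l_1$.

\begin{definition}
Let $Q$ be the set of pairs consisting of an {\it address} in $\mathbb Z/40\mathbb Z$ and a state. An element of $Q$ is {\it active} if its state is $h_4$ or $h_{28}$.

Our alphabet is $A=Q\times Q$. The letter $(c,x)$ has {\it control} $c$ and {\it datum} $x$. The address and the state of a letter are those of its control. The sequence $c_1x_1\cdots c_nx_n$ of elements of $Q$ {\it spells} the word $(c_1,x_1)\cdots(c_n,x_n)$.
\end{definition}

\begin{definition}
A {\it configuration} is a two-sided infinite word $W=(W_i)_{i\in\mathbb Z}$ over $A$ such that:
\begin{itemize}
\item[(C1)] the letter $W_i$ has address $i\bmod 40$;
\item[(C2)] the states form a concatenation of blocks, and $l_1$ occurs only in odd positions;
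\item[(C3)] every letter in state $h_{28}$ has an active datum.
\end{itemize}
A two-letter word is {\it admissible} if it occurs in some configuration.
\end{definition}

The division into blocks is unique, since they begin exactly at the states $h_0$ and $l_1$. We also call the corresponding subwords of $W$ blocks.

\begin{lemma}[On locality]\label{local}
If all two-letter subwords of a two-sided infinite word are admissible, then a shift of this word is a configuration.
\end{lemma}

\begin{proof}
The addresses are consecutive, so a shift satisfies (C1). Condition (C3) and the parity condition in (C2) now concern single letters, and hence they hold. It remains to find the blocks.

Each state has the same place in all blocks containing it, and is last either in all of them or in none. The last states are $h_0,\dots,h_8$, $h_{28}$ and $r_9$. In an admissible pair, a last state is followed by a state of place $1$. Any other state, of place $j$, is followed by a state of place $j+1$; this is an $l$ or an $h$ after an $l$, and an $r$ after an $h$ or an $r$.

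Cut the word after each last state. Every piece has places $1,2,\dots,k$ with $k\le9$. It does not begin with an $r$ or end with an $l$, so it has the form $l\cdots l\,h_s\,r\cdots r$. It ends at $h_s$ if $s\le8$, and at place $9$ otherwise. Thus it is $B_s$.
\end{proof}

\subsection{Defining relations}

For $0\le s<28$, {\it step $s$} turns $B_sB_0$ into $B_{s+1}$ if $s<8$, and turns $B_s$ into $B_{s+1}$ if $s\ge8$. It affects two adjacent letters. With $j=j_s$, their states change as follows:
$$
\begin{array}{rcll}
h_s\,h_0&\longrightarrow& l_j\,h_{s+1}&\quad\text{if } s<8,\\
h_s\,r_{j+1}&\longrightarrow& l_j\,h_{s+1}&\quad\text{if } s\ge8 \text{ and } j_{s+1}=j+1,\\
l_{j-1}\,h_s&\longrightarrow& h_{s+1}\,r_j&\quad\text{if } s\ge8 \text{ and } j_{s+1}=j-1.
\end{array}
$$
The addresses do not change. The two data are interchanged if this step of the route is exchanging, and stay in place otherwise.

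\begin{definition}
Let $S$ be the semigroup with zero generated by $A$, subject to the following relations.
\begin{itemize}
\item[(R1)] $u=0$ for every inadmissible two-letter word $u$.
\item[(R2)] $u=v$ whenever $u,v$ are admissible two-letter words and a step turns $u$ into $v$.
\item[(R3)] Let $u=v$ be a relation (R1) or (R2). Let $U$ be any five-letter word whose first four data spell $u$ and whose last control is active. If $v=0$, we impose $U=0$. Otherwise we impose $U=V$, where $V$ is obtained from $U$ by changing these four data so that they spell $v$.
\end{itemize}
Relations (R1) and (R2) are called {\it short}, and relations (R3) are called {\it long}.
\end{definition}

The alphabet is finite and all relations have length at most five, so $S$ is finitely presented.

\section{Decoding of words}\label{sim}

Any step that leads from a configuration to a configuration is an application of (R2), because both two-letter words involved are admissible.

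In a block $B_s$ of a configuration, with $s>0$, we can always undo step $s-1$: this preserves (C1)--(C3). Continuing, we bring all letters of the block to the state $h_0$. We call this {\it retracting} the block. It uses only relations (R2) inside the block.

\begin{definition}
For a configuration $W$, let $N(W)$ be the configuration obtained by retracting all its blocks, and let $y_i$ be the datum of $N(W)$ in position $i$. The {\it decoding} of $W$ is the two-sided infinite word $D(W)$ over $A$ with
$$
D(W)_m=(y_{2m-1},y_{2m}).
$$
\end{definition}

The word $D(W)$ need not be a configuration.

\begin{lemma}[On steps]\label{steps}
Applying a relation {\rm(R2)} to a configuration $W$, in either direction, gives a configuration $W'$ with $D(W')=D(W)$.
\end{lemma}

\begin{proof}
Let step $s$ turn $u$ into $v$. An occurrence of $v$ in $W$ lies in a block $B_{s+1}$. Replacing it by $u$ begins the retraction of this block, so $W'$ is a configuration and $N(W')=N(W)$.

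An occurrence of $u$ lies in a pair of blocks $B_sB_0$ if $s<8$, and in a block $B_s$ otherwise. Replacing it by $v$ produces $B_{s+1}$. The parity condition could fail only for $s=0$, and (C3) only for $s=27$. Both hold because $v$ is admissible. So $W'$ is a configuration, and $N(W)=N(W')$ by the previous case.
\end{proof}

An active control in a configuration $W$ stands at the end of a block $B_4$ or $B_{28}$. Suppose this block begins in position $2m-1$, and that $D(W)$ reads $(c_1,x_1)(c_2,x_2)\cdots$ from position $m$ on. The first four steps move no data, and the whole route acts by \eqref{perm}. Hence the states and data of the block are
\begin{equation}\label{two}
\begin{array}{ccccc}
l_1&l_2&l_3&l_4&h_4\\
c_1&x_1&c_2&x_2&c_3
\end{array}
\qquad\text{or}\qquad
\begin{array}{ccccccccc}
l_1&l_2&l_3&l_4&l_5&l_6&l_7&l_8&h_{28}\\
c_1&c_2&c_3&c_4&x_1&x_2&x_3&x_4&c_5
\end{array}.
\end{equation}

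\begin{lemma}[On long relations]\label{long}
Let $W$ be a configuration.

1) If a long zero relation applies to $W$, then some zero relation applies to $D(W)$.

2) If a long replacement turns $W$ into $W'$, then $W'$ is a configuration, and one replacement turns $D(W)$ into $D(W')$.
\end{lemma}

\begin{proof}
The five letters involved are the last five letters of one of the blocks \eqref{two}. A long replacement changes neither the controls nor the last datum of this block, so it preserves (C1)--(C3).

Let $\rho$ be the short relation from which the long one is made. In the block $B_4$, the relation $\rho$ is applied to $(c_1,x_1)(c_2,x_2)$, which is a subword of $D(W)$. In the block $B_{28}$, it is applied to the word spelled by $x_1x_2x_3x_4$, and $c_5$ is active by (C3). This is exactly an application of a long relation made from $\rho$ to the subword $(c_1,x_1)\cdots(c_5,x_5)$ of $D(W)$. In both cases the relation applied to $D(W)$ is a zero relation if and only if $\rho$ is.
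\end{proof}

\begin{definition}
A {\it code} of a word $v$ of length $n$ is a word of length $2n+1$ in which all states are $h_0$, the addresses are consecutive and begin with an odd one, and the first $2n$ data spell $v$.
\end{definition}

\begin{lemma}[On codes of zero words]\label{code}
If $v=0$ in $S$, then every code of $v$ equals zero in $S$.
\end{lemma}

\begin{proof}
Let $e$ be a code of a word $v$. By Section~\ref{conv}, it suffices to imitate one relation: if a zero relation applies to $v$ then $e=0$, and if a replacement turns $v$ into $v'$ then $e$ equals a code of $v'$. Extend $e$ to a configuration with all states $h_0$. Let the relation act on the subword $(c_1,x_1)\cdots(c_k,x_k)$ of $v$, where $k=2$ or $k=5$. The corresponding datum $c_1$ of $e$ is in an odd position, and at least $2k$ letters of $e$ follow it. Start the route of the head in this position.

If the relation is short, make four steps. This gives the first block of \eqref{two}. If it is long, make all $28$ steps. The last one respects (C3), since $c_5$ is active, and we get the second block of \eqref{two}. All these steps take place inside $e$ and lead from configurations to configurations, so they are relations (R2).

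In either case the four data to be acted on now immediately precede an active control, and we apply (R3). For a zero relation this gives $e=0$. For a replacement it changes the four data as required, and retracting the block gives a code of $v'$.
\end{proof}

\section{Completion of the proof}\label{fin}

\subsection{Nonzero words}

Choose $y_0\in Q$ arbitrarily, and define $y_i\in Q$ for the other integers $i$ by
$$
y_{2m-1}=(m\bmod 40,\ h_0),\qquad y_{2m}=y_m .
$$
Let $X$ be the configuration whose letter in position $i$ has control $(i\bmod40,\ h_0)$ and datum $y_i$. Then $N(X)=X$, and the two formulas say that $D(X)=X$.

\begin{lemma}[On the fixed word]\label{fixed}
No finite subword of $X$ equals zero in $S$.
\end{lemma}

\begin{proof}
Put $G_0=\{X\}$, and let $G_{k+1}$ be the set of configurations $W$ with $D(W)\in G_k$. As $D(X)=X$, we have $G_0\subseteq G_1$, and hence $G_k\subseteq G_{k+1}$ for all $k$. We prove by induction on $k$ that {\it no zero relation applies to a word $W\in G_k$, and every replacement turns $W$ into a word $W'\in G_{k+1}$.}

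Relations (R1) do not apply, since $W$ is a configuration. For (R2), Lemma~\ref{steps} gives a configuration $W'$ with $D(W')=D(W)\in G_k$. Suppose a long relation applies. Then $k\ge1$, because $X$ has no active controls, and so $D(W)\in G_{k-1}$. By Lemma~\ref{long} and the induction hypothesis, the relation is not a zero relation, $W'$ is a configuration, and $D(W')\in G_k$. This completes the induction.

Thus no finite sequence of replacements takes $X$ to a word to which a zero relation applies. A subword equal to zero would provide such a sequence.
\end{proof}

\subsection{Periodic words}

A word $w_1\cdots w_n$ has {\it period} $p\ge1$ if $w_i=w_{i+p}$ for $1\le i\le n-p$.

\begin{lemma}[On periodic words]\label{per}
Let $w$ be a word over $A$ of length $n$ with period $p$. If $n>p$ and $n\ge 2p-19$, then $w=0$ in $S$.
\end{lemma}

\begin{proof}
Assume the statement for all smaller periods. By (R1), we may suppose that all two-letter subwords of $w$ are admissible. Extend $w$ to a two-sided infinite word $W$ of period $p$. Since $n>p$, every two-letter subword of $W$ occurs in $w$. By Lemma~\ref{local}, we can number the positions so that $W$ is a configuration.

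By (C1), $p$ is divisible by $40$. Write $p=2q$, so that $q\ge20$. The shift by $p$ preserves $W$ and its division into blocks. Therefore $N(W)$ has period $p$, and $D(W)$ has period $q$.

Retract all blocks that lie entirely in $w$. This does not change $w$ as an element of $S$. These blocks cover $w$ except for at most eight letters at each end, so the new word contains a subword of $N(W)$ of length at least $n-16$. Omit at most one more letter at each end of this subword, so that it begins and ends in odd positions. What remains is a code of a subword $v$ of $D(W)$, with $2|v|+1\ge n-18$. Hence
$$
|v|\ \ge\ \frac{n-19}{2}\ \ge\ p-19\ =\ 2q-19\ >\ q .
$$
The word $v$ has period $q<p$, so $v=0$ by the induction hypothesis. By Lemma~\ref{code} its code is zero, and therefore $w=0$.
\end{proof}

\begin{proof}[Proof of the theorem]
The semigroup $S$ is finitely presented. By Lemma~\ref{fixed} it has nonzero words of every length. Nonzero words of different lengths are distinct, so $S$ is infinite. For any word $w$ of length $p\ge1$, the word $w^2$ has period $p$ and length $2p$. By Lemma~\ref{per}, $w^2=0$.
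\end{proof}

{\bf Remark.} Given $\varepsilon>0$, replace $40$ by an even number $M\ge40/\varepsilon$. The proof of Lemma~\ref{per} then works with $(1+\varepsilon)p-19$ in place of $2p-19$, since $\varepsilon q\ge20$. We obtain an infinite finitely presented semigroup in which every word of period $p$ and length at least $(1+\varepsilon)p$ is zero.

\begin{thebibliography}{99}

\bibitem{Ben} C.~H.~Bennett, {\it Logical reversibility of computation}, IBM J. Res. Develop. {\bf 17} (1973), 525--532.

\bibitem{DRS} B.~Durand, A.~Romashchenko, A.~Shen, {\it Fixed-point tile sets and their applications}, J. Comput. System Sci. {\bf 78} (2012), 731--764.

\bibitem{Gacs} P.~G\'acs, {\it Reliable computation with cellular automata}, J. Comput. System Sci. {\bf 32} (1986), 15--78.

\bibitem{IK1} I.~A.~Ivanov-Pogodaev, A.~Ya.~Kanel-Belov, {\it Finitely presented nilsemigroups: complexes with the property of uniform ellipticity}, Izv. Math. {\bf 85}:6 (2021), 1146--1180; arXiv:1912.01687.

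\bibitem{IK2} I.~A.~Ivanov-Pogodaev, A.~Ya.~Kanel-Belov, {\it Deterministic coloring of a family of complexes}, Fundam. Prikl. Mat. {\bf 24}:2 (2022), 37--180; arXiv:2007.02862.

\bibitem{I3} I.~A.~Ivanov-Pogodaev, {\it A semigroup of paths on a sequence of uniformly elliptic complexes}, Funktsional. Anal. i Prilozhen. {\bf 57}:2 (2023), 41--74.

\bibitem{IM} I.~Ivanov-Pogodaev, S.~Malev, {\it A construction of a finitely presented semigroup containing nonnilpotent nil ideal}, arXiv:1612.03965.

\bibitem{MH} M.~Morse, G.~A.~Hedlund, {\it Unending chess, symbolic dynamics and a problem in semigroups}, Duke Math. J. {\bf 11} (1944), 1--7.

\bibitem{OA} OpenAI, {\it An infinite finitely presented periodic group}, preprint, 23 September 2026, \texttt{github.com/openai/math}.

\bibitem{Thue} A.~Thue, {\it \"Uber unendliche Zeichenreihen}, Norske Vid. Selsk. Skr. I Mat.-Nat. Kl. {\bf 7} (1906), 1--22.

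\end{thebibliography}

\end{document}
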